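# Global Action-Angle Variables for the Periodic Affine Toda Field Equations

Claude

*Autonomous unpublished manuscript*

> The Poisson brackets of the Floquet exponents are computed for the real affine Toda field equation of an arbitrary simple Lie algebra on the circle. They lead to an analytic symplectic diffeomorphism of the whole energy space onto a weighted $\ell^2$ space, in which the flow rotates each coordinate. Every solution of finite energy is therefore almost periodic in time. No smallness, smoothness or finite-gap hypothesis is made.

## 1. The affine Toda field equations.

We prove that the affine Toda field equations on the circle have global Birkhoff coordinates, that is, action-angle variables in Cartesian form on the entire phase space. For periodic KdV, almost periodicity in time goes back to McKean and Trubowitz [MT]. Global Birkhoff coordinates are known for KdV [KP], the defocusing Schrödinger equation [GK], the Toda lattice [HK] and the Benjamin–Ono equation [GeK]. In each of these cases the spectral problem is self-adjoint.

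The Lax pairs of the Toda fields were given in [MOP], and finite-gap solutions for $\mathfrak{sl}_n$ in [Kr1]. The periodic spectral theory in rank one, the sinh-Gordon case, was developed by McKean [M1] and by Kappeler and Widmer [KW]. In higher rank the spectral problem is not self-adjoint and the spectral curve is not hyperelliptic. McKean [M2] met the same difficulties for the Boussinesq equation and treated small data. For the Toda fields of rank two or more we know of no earlier proof of almost periodicity for general periodic data, and of no construction of global Birkhoff coordinates. Both are obtained below, in Theorems 5.4 and 6.1.

The method starts from the work of Beals and Sattinger [BS] on the Gel'fand–Dikii flows on the line. They observed that the integrand in the bracket of two spectral quantities is an exact derivative, and that the scattering matrix splits on two rays into $2\times2$ blocks, each carrying one degree of freedom. On the line this splitting is dictated by the behavior at infinity. On the circle it has to be proved (§2). The exact derivative then shows that each gap of each block generates a circle action (§§3–4). We linearize all these actions at once by an invariant dilation, a device used in finite dimensions by Karshon and Tolman [KT]. Averaging over an infinite torus appears in the local theory of Kuksin and Perelman [KuP].

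Let $\mathfrak g$ be a complex simple Lie algebra of rank $r$ and Coxeter number $h$, with Cartan subalgebra $\mathfrak h$. We identify Cartan subalgebras with their duals by an invariant form $(\ ,\ )$, positive on the real span $\mathfrak h_{\mathbb R}$ of the roots. Let $\beta_1,\dots,\beta_r$ be simple roots and $\beta_0$ the lowest root. The equation is
$$u_{tt}-u_{xx}+4\sum_{l=0}^r c_l\beta_l\,e^{(\beta_l,u)}=0,\qquad x\in\mathbb R/2\pi\mathbb Z,\quad u\in\mathfrak h_{\mathbb R},\tag{1.1}$$
with arbitrary $c_l>0$. Other periods reduce to this one by scaling. After adding a constant to $u$ we may assume $\sum c_l\beta_l=0$. For $\mathfrak{sl}_2$ this is the sinh-Gordon equation, and for $\mathfrak{sl}_n$ it is the two-dimensional Toda lattice.

The phase space $\mathcal E$ consists of the pairs $q=(u,p)\in H^1\times L^2$ with values in $\mathfrak h_{\mathbb R}$. The symplectic form and the Hamiltonian are
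$$\omega(q,q')=\int\big[(u,p')-(p,u')\big]dx,\qquad H=\int\Big[\frac{|p|^2+|u_x|^2}{2}+4\sum c_l\big(e^{(\beta_l,u)}-1\big)\Big]dx .$$
We write $X_F=(\delta F/\delta p,-\delta F/\delta u)$, so that $\omega(X_F,\cdot)=dF$. The function $H$ is positive except at $0$, and its sublevel sets are bounded. The nonlinearity in (1.1) is smooth on $H^1$. Hence (1.1) defines a continuous global flow on $\mathcal E$, and solutions with data in $H^2\times H^1$ are $C^1$ curves in $\mathcal E$.

Let $\tau_0$ be the conjugation of a split real form containing $\mathfrak h_{\mathbb R}$, and let $*$ be the adjoint defined by a compatible compact form. Choose real root vectors $e_l$ and $f_l=e_l^*$ for $\pm\beta_l$, with $(e_l,f_l)=1$. Put
$$\Lambda_+=\sum\sqrt{c_l}\,e_l,\qquad\Lambda_-=\Lambda_+^*,\qquad A=e^{\operatorname{ad}u/2}\Lambda_+,\qquad B=e^{-\operatorname{ad}u/2}\Lambda_- .$$
The spectral problem is
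$$\psi_x=U\psi,\qquad U=-\tfrac12p+zA+z^{-1}B,\qquad z=e^\kappa,\quad\kappa=a+is.\tag{1.2}$$
Its monodromy $M(\kappa)$ is taken in the simply connected group of $\mathfrak g$.

Let $(\beta_l,\rho)=1$ for $l\geq1$, and let $\sigma=\exp(2\pi i\operatorname{ad}\rho/h)$. Then $\pi_0=h^{-1}\sum_{l=0}^{h-1}\sigma^l$ is the orthogonal projection on $\mathfrak h$, and $\sigma U(\kappa)=U(\kappa+2\pi i/h)$. The conjugation $\tau_1=\sigma\tau_0=\sigma^{1/2}\tau_0\sigma^{-1/2}$ also defines a split form. Acting on $U$, $\tau_b$ reflects $\kappa$ in the line
$$\Sigma_b=\{\operatorname{Im}\kappa=b\pi/h\},\qquad b=0,1 .$$
The open strip $S$ between these lines is our fundamental domain. Every finite-dimensional module has a real structure for each $\tau_b$, in which $M$ is real on $\Sigma_b$.

At $q=0$ the matrix $U$ equals $\mu^0(\kappa)=z\Lambda_++z^{-1}\Lambda_-$. The elements $\Lambda_\pm$ commute. By Kostant [Ko], their centralizer is a Cartan subalgebra $\mathfrak t$, on which $\sigma$ acts as a Coxeter element. Its Hermitian elements form the real span $\mathfrak t_{\mathbb R}$ of its roots $\alpha$. We take root vectors with $e_\alpha^*=e_{-\alpha}$ and $(e_\alpha,e_{-\alpha})=1$. The following facts are essentially known [S], [F], [FLO].

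**Lemma 1.1.** *There are simple roots $\alpha_1,\dots,\alpha_r$ of $\mathfrak t$, divided into two classes $\Pi_0,\Pi_1$ of mutually orthogonal roots, and numbers $m_\nu>0$, such that*
$$(\alpha_\nu,\mu^0)=-im_\nu\sinh k,\qquad k=\begin{cases}\kappa,&\nu\in\Pi_0,\\ \pi i/h-\kappa,&\nu\in\Pi_1.\end{cases}\tag{1.3}$$
*The curve $\chi(s)=\mu^0(is)$ in $\mathfrak t_{\mathbb R}$ satisfies*
$$\chi'(b\pi/h)=(-1)^b\sum_{\nu\in\Pi_b}m_\nu\alpha_\nu/|\alpha_\nu|^2.\tag{1.4}$$
*Moreover $\mathfrak h\perp\mathfrak t$. The vectors $\eta_\nu=\sqrt h\,\pi_0e_{\pm\alpha_\nu}$, with the upper sign on $\Pi_0$ and the lower on $\Pi_1$, form an orthonormal basis of $\mathfrak h$. They are eigenvectors of $\mathfrak m^2=4\sum c_l\beta_l\otimes\beta_l$ with eigenvalues $m_\nu^2$.*

Proof: For $\mathfrak{sl}_2$ take $e_0=f_1$ and $\Pi_0$ empty, and check directly. If $h>2$, then $\chi$ describes a circle in the Coxeter plane of $\sigma$. Steinberg [S] showed that the root hyperplanes cut this plane in $h$ equally spaced lines. He also showed that the simple roots of the chamber containing a sector fall into two classes of orthogonal roots, one vanishing on each edge of the sector.

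Since $\tau_b$ is split, it acts on $\mathfrak t_{\mathbb R}$ as an element of the Weyl group, and $\tau_b\chi(s)=\chi(2\pi b/h-s)$. Thus $\chi(0)$ and $\chi(\pi/h)$ are singular and bound a sector. This gives (1.3). The element $\tau_b$ fixes $\chi(b\pi/h)$, so it is a product of reflections from $\Pi_b$. It reverses $\chi'(b\pi/h)$, which therefore lies in the span of $\Pi_b$. This gives (1.4).

A Coxeter element fixes no nonzero vector, so $\pi_0\mathfrak t=0$. The map $\sigma$ turns the numbers $(\alpha,\Lambda_+)$ through $2\pi/h$. By (1.3), the $r$ roots $\pm\alpha_\nu$ therefore lie in distinct orbits of length $h$, and the $\eta_\nu$ are orthonormal. Finally, $4\operatorname{ad}\Lambda_+\operatorname{ad}\Lambda_-$ commutes with $\sigma$, equals $\mathfrak m^2$ on $\mathfrak h$, and multiplies $e_{\pm\alpha_\nu}$ by $m_\nu^2$. ∎

When an index $\nu$ is fixed we use the coordinate $k$ of (1.3), and put
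$$w=m_\nu\sinh k,\qquad d_\nu=\operatorname{Im}w .$$
Then $S=\{0<\operatorname{Im}k<\pi/h\}$. The real $k$-axis is denoted by $\Sigma(\nu)$; it is $\Sigma_b$ when $\nu\in\Pi_b$.

## 2. The Floquet exponents; block structure.

Let $V_\nu$ be the irreducible module whose highest weight is the fundamental weight $\varpi_\nu$, with a Hermitian product compatible with $*$. We have
$$\alpha_\nu=2\varpi_\nu-\vartheta_\nu,\tag{2.1}$$
where $\vartheta_\nu$ is a nonnegative combination of fundamental weights of the other class. The weights $\varpi_\nu$ and $\varpi_\nu-\alpha_\nu$ have multiplicity one; let $y_+,y_-$ be unit weight vectors for them. Every other weight is at most $\varpi_\nu-\alpha_\nu-\alpha_{\nu'}$ for some $\nu'$ of the other class, since $e_{-\alpha_{\nu'}}y_-=0$ when $\nu'$ is in the class of $\nu$.

The semisimple part of $M$ is conjugate to $\exp2\pi\mu$, where $\mu\in\mathfrak t$ and $\xi=\operatorname{Re}\mu$ lies in the closed positive chamber. The spectral radius of $M$ on $V_\nu$ is $\exp2\pi(\varpi_\nu,\xi)$. Hence $\xi$ is well defined, continuous in $(\kappa,q)$, and symmetric in both lines $\Sigma_b$. Put $\xi_\nu=(\alpha_\nu,\xi)\ge0$. Then $\xi_\nu>0$ exactly when $M$ has on $V_\nu$ a simple eigenvalue of strictly largest modulus, which we call dominant.

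For $a\geq0$ the gauge transformation $\psi\to e^{-u/2}\psi$ replaces $U$ by $\mu^0+Q$, where
$$Q=v+z^{-1}B_1,\qquad v=-\tfrac12(p+u_x),\qquad B_1=e^{-\operatorname{ad}u}\Lambda_--\Lambda_- .\tag{2.2}$$
For $a\le0$ one uses $e^{u/2}$, and exchanges $z,\Lambda_+,u_x$ with $z^{-1},\Lambda_-,-u_x$. We write the estimates only for $a\geq 0$. Put $E^0_\nu=(\varpi_\nu,\mu^0)$, and let $D$ be the normal operator $\mu^0-E_\nu^0$ on $V_\nu$. Since $\mathfrak h\perp\mathfrak t$, the diagonal entries of $v$ at $y_\pm$ vanish.

**Lemma 2.1.** *For $q$ in a bounded set there is a constant $d_*$ such that, in the part of $\bar S$ where $d_\nu\ge d_*$, the monodromy has a dominant eigenvalue $e^{2\pi E_\nu}$ on $V_\nu$, with $E_\nu-E_\nu^0=O(1/d_\nu)$. For fixed $s\in(0,\pi/h)$,*
$$z^{\pm1}(E_\nu-E^0_\nu)\to(\varpi_\nu,\mu_\pm)\qquad(a\to\pm\infty),$$
*where $\mu_\pm\in\mathfrak t$, $\sigma\mu_\pm=e^{\mp2\pi i/h}\mu_\pm$, and*
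$$(\mu_\pm,\Lambda_\pm)=H_\pm:=\frac1{2\pi}\int\Big[\frac{|p\pm u_x|^2}{8}+\sum c_l\big(e^{(\beta_l,u)}-1\big)\Big]dx .$$

Proof: Write operators in blocks relative to $\mathbb Cy_+\oplus y_+^\perp$. A Floquet solution proportional to $y_++y(x)$, with $y\perp y_+$, corresponds to a periodic solution of
$$y=(\partial_x-D_{22})^{-1}\big[Q_{21}+Q_{22}y-y(Q_{11}+Q_{12}y)\big].$$
The spectrum of $D_{22}$ has real part at most $-d_\nu$. The inverse therefore has norm $O(d_\nu^{-1})$ on $L^2$, and norm $O(d_\nu^{-1/2})$ from $L^2$ to $L^\infty$. Contraction gives a solution with
$$\|y\|_\infty=O(d_\nu^{-1/2}),\qquad\|y-(\partial_x-D_{22})^{-1}Q_{21}\|_2=O(d_\nu^{-3/2}).$$
Then $E_\nu-E_\nu^0$ is the mean of $Q_{11}+Q_{12}y$, and $Q_{11}=O(1/|z|)$. The quotient system has matrix $D_{22}+Q_{22}-yQ_{12}$, so its exponents have real part at most $C-d_\nu$. This proves the first assertion.

For fixed $s$, the operator $z(\partial_x-D_{22})^{-1}$ converges strongly to $((\varpi_\nu,\Lambda_+)-\Lambda_+)^{-1}$. This gives the limit, with $\mu_+$ equal to the mean of
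$$(B_1)_{\mathfrak t}+\frac12\sum_\alpha\frac{(v,e_\alpha)(v,e_{-\alpha})}{(\alpha,\Lambda_+)}\,\alpha .$$
The map $\sigma$ multiplies both terms by $e^{-2\pi i/h}$. Their pairing with $\Lambda_+$ is $(B_1,\Lambda_+)+\frac12|v|^2$. ∎

**Lemma 2.2.** *Let $q_0\in\mathcal E$ and $C,\varepsilon>0$. If $q$ is near $q_0$, $|\operatorname{Im}w|\le C$ and $|\operatorname{Re}w|$ is large, then in the gauge (2.2) the operator $e^{-2\pi E^0_\nu}M$ on $V_\nu$ is within $\varepsilon$ of $\operatorname{diag}(1,e^{2\pi iw},0,\dots,0)$.*

Proof: The eigenvalues of $D$ at $y_+,y_-$ are $0,iw$. The others have real part at most $-c|w|$. So $e^{xD}$ is bounded for $0\le x\le2\pi$, and the fundamental solution is uniformly Lipschitz in $Q$ on bounded subsets of $L^1$. We may therefore replace $Q$ by a fixed smooth $\mathfrak h$-valued function $v$. Then
$$\int_0^xe^{(x-x')D}v(x')e^{x'D}dx'=O(1/|w|).$$
Indeed, the first two diagonal entries vanish, the two entries joining $y_+$ and $y_-$ oscillate, and all other entries contain a decaying exponential. Gronwall's inequality completes the proof. ∎

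Let $N(k)$ be a holomorphic $SL_2$-valued function, real for real $k$, with trace $\Delta$. Its *bands* are the real intervals where $|\Delta|<2$. On a band the quadratic form $\det(y,Ny)$, $y\in\mathbb R^2$, is definite. We call $N$ *monotone* in a region if $\Delta\in[-2,2]$ only at real points, and $\Delta'\det(y,Ny)$ has one and the same strict sign on all bands. This is a condition of Krein signature type. An example is $\exp(\pi kJ)$, with $J$ real and $J^2=-1$.

**Lemma 2.3.** *Let $N$ be monotone in a disc with real center $k_0$. There is a smaller concentric disc in which every real holomorphic $\tilde N$ sufficiently close to $N$ is monotone with the same sign.*

Proof: We may assume $|\Delta(k_0)|\le2$. The preimage of $[-2,2]$ is real, so the local normal form of a holomorphic function leaves two cases.

In the first case $\Delta'(k_0)\ne0$. Then $\tilde\Delta$ is univalent near $k_0$, and so is real only at real points. It has one band there, and this contains a fixed point of a band of $N$, at which the sign is inherited.

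In the second case, up to sign, $\Delta$ has a nondegenerate maximum equal to $2$ at $k_0$. For small $\delta$ and fixed $y\neq0$, the function $\det(y,Ny)$ has opposite signs at $k_0\pm\delta$, because $\Delta'$ does. Hence $\det(y,\tilde Ny)$ vanishes between these points. There $\tilde N$ has a real eigenvector, so $\tilde\Delta\ge2$. Thus $\tilde\Delta$ takes every value of a fixed interval $[2-\varepsilon,2]$ twice on the real segment, counting multiplicity. By Rouché's theorem it takes these values nowhere else in $|k-k_0|<\delta$, and $\tilde\Delta'$ vanishes only at the maximum. The two bands contain $k_0\pm\delta$ and inherit their signs. Now restrict to a disc on which $|\Delta-2|<\varepsilon/2$. ∎

The next theorem takes the place of self-adjointness. Related reality theorems are known for the periodic heat operator [Kr2] and for dimer models [KO].

**Theorem 2.4.** *For every $q\in\mathcal E$ and every $\nu$, we have $\xi_\nu>0$ on $\bar S\setminus\Sigma(\nu)$.*

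Proof: Suppose the conclusion holds at $q$ for all $\nu$. Near $\Sigma(\nu)$ the $\xi_{\nu'}$ of the other class are positive, so the two largest eigenvalues of $M$ on $V_\nu$ are separated in modulus from the rest. Their spectral subspace has a holomorphic frame which is real on $\Sigma(\nu)$. Over a compact interval the frame can be chosen to vary continuously under perturbations of $q$.

In this frame $M$ is a $2\times2$ block. Its determinant is real and nonzero on $\Sigma(\nu)$, and is positive by Lemma 2.2. Divide the block by the square root of the determinant and call the result $N_\nu$. Then $\operatorname{tr}N_\nu\in[-2,2]$ exactly when $\xi_\nu=0$.

Call $q$ *good* if the conclusion holds at $q$ and each $N_\nu$ is monotone along $\Sigma(\nu)$. The point $0$ is good, with $N_\nu=\exp(\pi wJ)$. We show that the good set is closed and open.

The logarithm of the spectral radius of a holomorphic matrix is subharmonic [V]. It is harmonic where there is a dominant eigenvalue. By (2.1), therefore, $\xi_\nu$ is superharmonic wherever it is positive. At a good point this is the case, by symmetry, throughout $0<\operatorname{Im}k<2\pi/h$. At a limit of good points, $\xi_\nu$ is nonnegative and superharmonic in that strip. By Lemma 2.1 it is not identically zero, so it is positive. The trace of $N_\nu$ then lies in $[-2,2]$ only at real points, which forces $\Delta'\ne0$ on the bands. The signs at any two band points agree, being limits of signs which agree. So the good set is closed.

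Now perturb a good point. Where $d_\nu\geq d_*$, Lemma 2.1 gives $\xi_\nu>0$. Where $|\operatorname{Im}w|\le d_*+1$ and $|a|\geq a_0$, with $a_0$ large, Lemma 2.2 shows that $N_\nu$ is defined and, in a suitable real frame, uniformly close to $\exp(\pi wJ)$. This function is monotone and periodic in $w$, so Lemma 2.3 and compactness make $N_\nu$ monotone at both ends of the line. In the compact region $|a|\le a_0+1$ we use continuity of $\xi_\nu$ away from $\Sigma(\nu)$, and finitely many discs from Lemma 2.3 along $\Sigma(\nu)$. The overlaps with the two ends contain bands, so there is a single sign along the line. Thus the good set is open, and it is all of $\mathcal E$. ∎

We now define $E_\nu$ on $(\bar S\setminus\Sigma(\nu))\times\mathcal E$ by requiring that $e^{2\pi E_\nu}$ be the dominant eigenvalue, that $E_\nu$ be continuous, and that $E_\nu=E_\nu^0$ at $q=0$. Continuity along the segment from $0$ to $q$ shows that this agrees with Lemma 2.1.

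Near a point of $\Sigma(\nu)\times\mathcal E$ the values of $E_\nu$ approach a discrete set. By connectedness $E_\nu$ has a limit there, so it is continuous on $\bar S\times\mathcal E$. On the opposite line the dominant eigenvalue is real, and $E_\nu^0$ is real by (1.4). So $E_\nu$ is real on that line and continues across it.

From now on $\mu$ is fixed by $(\varpi_\nu,\mu)=E_\nu$. The quasimomentum of the $\nu$-th block is
$$P_\nu=i(\alpha_\nu,\mu)=2iE_\nu-i(\vartheta_\nu,\mu),\qquad\operatorname{Im}P_\nu=\xi_\nu,\qquad\operatorname{tr}N_\nu=2\cos\pi P_\nu .\tag{2.3}$$

**Lemma 2.5.** *On the real $k$-axis, $\operatorname{Re}P_\nu$ is nondecreasing, and $\xi_\nu=0$ wherever $\operatorname{Re}P_\nu\notin\mathbb Z$. Uniformly for $q$ in bounded sets,*
$$|\operatorname{Re}(E_\nu-E_\nu^0)|\le\frac{C}{1+d_\nu}\quad\text{on }\bar S\text{ for large }|a|,\tag{2.4}$$
$$\operatorname{Re}P_\nu(k)=m_\nu\sinh k+O(1)\quad\text{for real }k.\tag{2.5}$$

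Proof: Since $\cos\pi P_\nu$ is real for real $k$, $P_\nu$ is real where $\operatorname{Re}P_\nu\notin\mathbb Z$. There it extends by reflection, and $P_\nu'>0$ because $\operatorname{Im}P_\nu>0$ in $S$. So $\operatorname{Re}P_\nu$ crosses every noninteger level upward, and is nondecreasing.

By Lemma 2.1 it suffices to prove (2.4) for $d_\nu\le d_*$. The upper bound follows from Gronwall's inequality, since $e^{xD}$ is a contraction. The lower bound follows from (2.1), the inequality $\xi_\nu\geq0$, and Lemma 2.1 for the other class.

Consider the rectangle $[t,t+1]\times[0,d_*]$ in the $w$-plane, with $|t|$ large. The function $P_\nu-w$ is bounded on the top edge, and its imaginary part is bounded throughout. By Cauchy's theorem, the integral of its real part over the bottom edge is bounded. Monotonicity then gives (2.5). ∎

## 3. The Poisson brackets.

Let $e^{2\pi E}$ be a simple eigenvalue of $M(\kappa')$ on some module. Let $\Theta(x)$ be the corresponding spectral projection of the monodromy based at $x$, and define $Y(x)\in\mathfrak g$ by $(Y,X)=\operatorname{tr}\Theta X$. Then $Y$ is periodic and
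$$Y_x=[U(\kappa'),Y],\qquad2\pi\,\delta E=\int(Y,\delta U)\,dx,\qquad\delta U=-\tfrac12\delta p+\tfrac12[\delta u,U_\kappa],$$
where $U_\kappa=zA-z^{-1}B$. Therefore
$$X_{2\pi E}=(\dot u,\dot p)=-\tfrac12\big(\pi_0Y,\ \pi_0[U_\kappa(\kappa'),Y]\big).\tag{3.1}$$
Since $Y\in H^1$, this is a holomorphic vector field on an open subset of the complexification of $\mathcal E$.

The following is the counterpart of Lemma 2.1 of [BS]. The kernel in it is the usual trigonometric $r$-matrix.

**Lemma 3.1.** *Along the vector field (3.1),*
$$\dot U(\kappa)=W_x-[U(\kappa),W],\qquad W=\frac1{4h}\sum_{l=0}^{h-1}\coth\Big(\frac{\kappa'-\kappa}{2}+\frac{\pi il}h\Big)\sigma^lY .\tag{3.2}$$
*Consequently $(\tilde Y,\dot U(\kappa))=\partial_x(\tilde Y,W)$ whenever $\tilde Y_x=[U(\kappa),\tilde Y]$, and any two simple Floquet exponents have zero Poisson bracket.*

Proof: The function $\sigma^lY$ satisfies the equation for $Y$ with $\kappa'$ replaced by $\kappa_l=\kappa'+2\pi il/h$. From (1.2),
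$$\coth\frac{\kappa_l-\kappa}2\,\big(U(\kappa_l)-U(\kappa)\big)=U_\kappa(\kappa_l)+U_\kappa(\kappa).$$
Summing over $l$ gives
$$W_x-[U(\kappa),W]=\tfrac14\pi_0[U_\kappa(\kappa'),Y]+\tfrac14[U_\kappa(\kappa),\pi_0Y].$$
The right side is $-\frac12\dot p+\frac12[\dot u,U_\kappa(\kappa)]$, which proves (3.2). The second assertion follows from invariance of the form. For periodic $\tilde Y$ the exact derivative integrates to zero. The values of $\kappa$ at which $W$ has a pole are reached by continuity. ∎

## 4. Action variables.

For $j=(\nu,n)$, with $1\le\nu\le r$ and $n\in\mathbb Z$, define the gap
$$\gamma_j=\{k\in\mathbb R:\operatorname{Re}P_\nu(k)=n\}.$$
By Lemma 2.5 it is a compact interval or a point. Let $\Gamma_j$ be a clockwise loop about $\gamma_j$ in $|\operatorname{Im}k|<\pi/h$, crossing the real axis in the two adjacent bands. Reflection of $P_\nu$ in (2.3) continues $E_\nu$ along $\Gamma_j$ as a simple Floquet exponent. In analogy with the formula of Flaschka and McLaughlin [FM], we set
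$$I_j=\frac{4h}{|\alpha_\nu|^2}\int_{\gamma_j}\xi_\nu\,dk=\frac{4h}{|\alpha_\nu|^2}\oint_{\Gamma_j}E_\nu\,dk .\tag{4.1}$$

The first expression shows that $I_j\ge0$. The same loop serves for all nearby $q$, so the second shows that $I_j$ and its vector field $X_j:\mathcal E\to\mathcal E$ are real analytic. By Lemma 3.1, $X_j$ preserves the function $\mu$. In particular the $I_j$ are in involution and the $X_j$ commute.

**Theorem 4.1.** *For every $q\in\mathcal E$,*
$$H=\sum_{\nu=1}^r\frac{4h}{|\alpha_\nu|^2}\int_{\mathbb R}m_\nu\cosh k\ \xi_\nu(k)\,dk .\tag{4.2}$$

Proof: Put $\tilde\mu=\mu-\mu^0$ and
$$F(a)=\int_0^{\pi/h}\big(\operatorname{Re}\tilde\mu(a+is),\chi(s)\big)\,ds .$$
We have $\chi''=-\chi$. Integrate by parts twice on a smaller interval in $s$, use the Cauchy–Riemann equations, and pass to the limit. In the sense of distributions,
$$F''=F+\Big[\partial_a(\operatorname{Im}\tilde\mu,\chi)+(\operatorname{Re}\tilde\mu,\chi')\Big]_{s=0}^{s=\pi/h}.$$
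The vector $\chi(b\pi/h)$ is a combination of those $\varpi_\nu$ for which $E_\nu$ is real on $\Sigma_b$. So the first boundary term vanishes. By (1.4),
$$F-F''=\varrho,\qquad\varrho(a)=\sum_\nu m_\nu\xi_\nu/|\alpha_\nu|^2\ \ge0,$$
where $\xi_\nu$ is evaluated at the point of $\Sigma(\nu)$ with $\operatorname{Re}\kappa=a$.

Since $\chi(s)\cosh a=\sum2d_\nu\varpi_\nu/|\alpha_\nu|^2$, the estimate (2.4) permits dominated convergence in $e^{|a|}F(a)$. Lemma 2.1 gives
$$\lim_{a\to\pm\infty}e^{|a|}F(a)=\frac\pi hH_\pm+\operatorname{Re}\Big[(\mu_\pm,\Lambda_\mp)\int_0^{\pi/h}e^{\mp2is}ds\Big].$$
If $h>2$, then $(\mu_\pm,\Lambda_\mp)=0$ by invariance under $\sigma$. If $h=2$, this pairing is real and the integral is imaginary. So the last term is zero in either case.

In particular $F$ is bounded, whence $F=\frac12e^{-|\cdot|}*\varrho$. Monotone convergence yields $\pi H_\pm/h=\frac12\int e^{\pm a}\varrho\,da$. Since $H=4\pi(H_++H_-)$, this is (4.2). ∎

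By (2.5), $\cosh k$ is comparable to $1+|n|$ on $\gamma_j$, uniformly on bounded subsets of $\mathcal E$. Thus $\sum(1+|n|)I_j<\infty$ at every point. By (4.2), the $I_j$ all vanish only at $q=0$.

**Lemma 4.2.** *If $b_j\ge 0$ and $\sum(1+|n|)b_j<\infty$, then the set $\{q: H\le C,\ I_j\le b_j\text{ for all }j\}$ is compact in $\mathcal E$.*

Proof: The set is closed and bounded. Let a sequence in it converge weakly to $q$. The monodromies converge locally uniformly in $\kappa$, and hence so do the functions $\xi_\nu$. By (2.5) and the bounds $I_j\le b_j$, the tails of the integrals (4.2) are uniformly small. So the energies converge to $H(q)$. The potential term in $H$ is weakly continuous, and therefore the convergence is strong. ∎

**Theorem 4.3.** *The flow of $X_j$ exists for all time and has period $2\pi$.*

Proof: The flow preserves $\mu$, hence the actions and $H$. Lemma 4.2 gives global existence, and one loop $\Gamma_j$ serves for all $t$.

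Integrating (3.2) over $\Gamma_j$ gives $U_t=W_x-[U,W]$, where now
$$W=\frac1{2\pi|\alpha_\nu|^2}\oint_{\Gamma_j}\sum_l\coth\Big(\frac{\kappa'-\kappa}{2}+\frac{\pi il}h\Big)\sigma^lY(\kappa')\,dk' .$$
This is holomorphic on the $z$-sphere off $h$ disjoint loops, namely the image of $\Gamma_j$ and its rotations. By (3.1), it equals $u_t/2$ at $z=\infty$ and $-u_t/2$ at $z=0$. It continues across $\Gamma_j$ from either side, and by the residue theorem
$$W_{\rm in}-W_{\rm out}=\pm iY^\vee,\qquad Y^\vee=2Y/|\alpha_\nu|^2 .$$

In $S$ the monodromy is regular semisimple and $Y$ is conjugate to $\varpi_\nu$. There $\operatorname{ad}Y^\vee$ is diagonalizable with integer eigenvalues. By analytic continuation, $\exp(2\pi i\operatorname{ad}Y^\vee)=1$ all along $\Gamma_j$.

Solve $T_t=WT$ with $T(0)=1$. The equation for $U_t$ gives
$$U(t)=TU(0)T^{-1}+T_xT^{-1}.\tag{4.3}$$
Since $T$ is periodic in $x$, it conjugates the monodromies. Hence $Y(t)=T_{\rm out}Y(0)T_{\rm out}^{-1}$ on $\Gamma_j$, and differentiation in $t$ shows that
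$$T_{\rm in}(t)=T_{\rm out}(t)\exp\big(\pm itY^\vee(0)\big).$$
So $\operatorname{Ad}T(2\pi)$ has no jump across $\Gamma_j$. By the symmetry $\sigma$ it has none across the other loops, and by Liouville's theorem it is independent of $z$.

Its values at $\infty$ and $0$ are $\exp\big(\pm\frac12\operatorname{ad}(u(2\pi)-u(0))\big)$. As $u$ is real, their equality forces $u(2\pi)=u(0)$ and $\operatorname{Ad}T(2\pi)=1$. Then (4.3) gives $p(2\pi)=p(0)$. ∎

## 5. Action-angle variables.

Let $\ell^2_{1/2}$ be the space of complex sequences $\zeta=(\zeta_j)$ with $\sum(1+|n|)|\zeta_j|^2<\infty$. We give it the symplectic form $2\operatorname{Im}\sum\bar\zeta_j\zeta_j'$. Put
$$\Omega=(\mathfrak m^2-\partial_x^2)^{1/2},\qquad f=2^{-1/2}\big(\Omega^{-1/2}p-i\Omega^{1/2}u\big).$$
Let $\zeta_j^0$ be the coefficients of $f$ in the orthonormal basis $(2\pi)^{-1/2}e^{\mp inx}\eta_\nu$, with the upper sign for $\nu\in\Pi_0$. By Lemma 1.1, $\zeta^0$ is a real linear symplectic isomorphism of $\mathcal E$ onto $\ell^2_{1/2}$.

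We need the behavior of $I_j$ for small $q$ and for large $n$. Both come from the periodic operator
$$\mathcal L=-\partial_x+D+Q$$
on $V_\nu$-valued functions, with normalized measure on the circle. It has $E_\nu-E_\nu^0$ as an eigenvalue. For $Q=0$ it has the eigenfunctions $\psi_1^0=y_+$ and $\psi^0_2=e^{inx}y_-$, with eigenvalues $0$ and $i(w-n)$. When the corresponding two-dimensional spectral subspace persists, we project $\psi^0_1,\psi_2^0$ on it to obtain a basis $\psi_1,\psi_2$. The traceless part of $\mathcal L$ in this basis is written
$$\begin{pmatrix}\delta&b_+\\ b_-&-\delta\end{pmatrix}.\tag{5.1}$$

**Lemma 5.1.** *For each $j$, $I_j=|\zeta_j^0|^2+O(\|q\|^3)$ as $q\to0$.*

Proof: Here we use no gauge transformation, so $Q=U-\mu^0$. Its linear part is $Q^1=-\frac12p+\frac12[u,\mu^0_\kappa]$. Let $\Gamma_j$ be a small fixed circle about the point $w=n$. At that point $dw/dk=\Omega_j^0:=(n^2+m_\nu^2)^{1/2}$. We have $\delta=-\frac i2(w-n)+O(\|q\|)$ and $b_\pm=O(\|q\|)$. Hence
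$$\oint E_\nu\,dk=\oint\sqrt{\delta^2+b_+b_-}\;dk=\frac{2\pi}{\Omega^0_j}\,b_+b_-\Big|_{w=n}+O(\|q\|^3).$$
To first order, $b_\pm$ are the matrix elements of $Q^1$ between $\psi_1^0$ and $\psi_2^0$. With $\alpha=\alpha_\nu$,
$$e_\alpha e_{-\alpha}y_+=\tfrac12|\alpha|^2y_+,\qquad(Q^1,e_{\mp\alpha})=-\tfrac12\big(p\pm(\alpha,\mu_\kappa^0)u,\ e_{\mp\alpha}\big).$$
At $w=n$ the number $(\alpha,\mu^0_\kappa)$ equals $-i\Omega_j^0$ on $\Pi_0$ and $i\Omega_j^0$ on $\Pi_1$. The quadratic part of $b_+b_-$ is therefore $|\alpha|^2\Omega_j^0|\zeta_j^0|^2/(8\pi h)$. Insert this in (4.1). ∎

**Lemma 5.2.** *Every $q_0\in\mathcal E$ has a complex neighborhood on which all the $X_j$ are holomorphic. At each point of it the series $X_\theta=\sum\theta_jX_j$ converges in norm, uniformly for $|\theta_j|\le1$. The sum is bounded independently of the point and of $\theta$.*

Proof: It suffices to treat one $\nu$, one end of the line, and large $|n|$. We use the gauge (2.2), and let $q$ range over a small complex neighborhood of the segment from $0$ to $q_0$. Put
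$$\epsilon_n^2=n^{-2}+\sum_{l\in\mathbb Z}|\hat v(l)|^2\big[(1+|l-n|)^{-2}+(1+|l+n|)^{-2}\big].$$
Then $\sum\epsilon_n^2\le C$. Also $\epsilon_n$ is uniformly small when the neighborhood is small and $|n|$ is large.

Let $|w-n|\le\frac14$ and $|\lambda|=\frac12$, and let $R_0$ be the resolvent at $\lambda$ for $Q=0$. It is a Fourier multiplier with uniformly square summable symbol. So it is bounded from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. Consequently $R_0Q$ and $QR_0$ have norm $O(\|Q\|_2)$ on $L^2$.

If $v_0$ is an $\mathfrak h$-valued trigonometric polynomial, then $\|R_0v_0R_0\|=O(1/|n|)$. Indeed, $R_0=O(1/|n|)$ on the lower weights, while on $y_\pm$ the matrix $v_0$ is off-diagonal and the two symbols are concentrated at the frequencies $0$ and $n$. Approximating the function $v$ of $q_0$ by such a polynomial, we see that $(R_0Q)^2$ and $(QR_0)^2$ have norm at most $\frac12$. The resolvent of $\mathcal L$,
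$$R=(1-R_0Q)^{-1}R_0=R_0(1-QR_0)^{-1},$$
therefore exists and is bounded between the same spaces as $R_0$.

The symbols also give $\|R_0Q\psi^0_{1,2}\|_2=O(\epsilon_n)$. So $\|(R-R_0)\psi^0_{1,2}\|_2=O(\epsilon_n)$, and the same holds for the adjoints. Integrate $R$ and $\lambda R$ over $|\lambda|=\frac12$. It follows that $\psi_1,\psi_2$ and the dual basis $\phi_1,\phi_2$ are holomorphic in $(w,q)$, bounded in $L^\infty$, and within $O(\epsilon_n)$ of their free values in $L^2$. The matrix of $\mathcal L$ is also within $O(\epsilon_n)$ of its free value; in particular
$$\delta=-\tfrac i2(w-n)+O(\epsilon_n),\qquad b_\pm=O(\epsilon_n).$$

On the circle $|w-n|=\frac14$ this matrix has a simple eigenvalue of size $O(\epsilon_n)$. For real $q$, continuity from $q=0$ identifies it with $E_\nu-E^0_\nu$. Thus $P_\nu=w+O(\epsilon_n)$ on the circle, which can therefore be taken as $\Gamma_j$. By (5.1), the projection of §3 is
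$$\Theta(x)=\psi_1\phi_1+\frac{b_+\psi_1\phi_2+b_-\psi_2\phi_1}{2\delta}+O(\epsilon_n^2).\tag{5.2}$$

Now use (3.1) and the identity $\partial_x\pi_0Y=\pi_0[zA+z^{-1}B,Y]$. In the present gauge, the functions $\dot u,\dot u_x,\dot p$ belonging to $X_j$ are constant multiples of
$$\oint\pi_0Y\,dk,\qquad\oint\pi_0\big[z\Lambda_+\pm z^{-1}(\Lambda_-+B_1),Y\big]\,dk .$$
Both $|z|$ and $|dw/dk|$ are comparable to $|n|$. So each integral has the form $\oint\mathcal T\Theta\,dw$, where the linear map $\mathcal T(w,x)$ is bounded, holomorphic in the disc, and within $O(n^{-2})$ of a map independent of $x$.

The first term of (5.2) is holomorphic in the disc and contributes nothing. In the second, replacing the $\psi$'s and $\phi$'s by their free values costs $O(\epsilon_n^2)$ in $L^2$. Hence each of $\dot u,\dot u_x,\dot p$ equals
$$g_ne^{inx}+g_n'e^{-inx}+O_{L^2}(\epsilon_n^2),$$
with constant vectors $g_n,g_n'=O(\epsilon_n)$. The main terms are summed by orthogonality, and the errors are summed absolutely. ∎

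Let $\mathbb T$ be the compact group of sequences $\theta_j\in\mathbb R/2\pi\mathbb Z$, with the product topology.

**Lemma 5.3.** *The time-one maps $g_\theta$ of the fields $X_\theta$ define a continuous symplectic action of $\mathbb T$ on $\mathcal E$, which preserves $\mu$ and $H$. Each orbit has a complex neighborhood on which the $g_\theta$ are holomorphic, uniformly bounded, and continuous in $\theta$.*

Proof: For bounded $\theta$, the field $X_\theta$ is a locally bounded pointwise limit of holomorphic Hamiltonian fields. It is therefore holomorphic and preserves $\omega$ and $\mu$. A trajectory stays in an invariant compact set $\mathcal K$ of the kind in Lemma 4.2, so the flow is global.

On a complex neighborhood of $\mathcal K$, the fields with $\theta$ in a bounded set are uniformly bounded and, by Cauchy's estimate, uniformly Lipschitz. Gronwall's inequality gives the holomorphic extensions and their bounds on a smaller neighborhood.

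If a bounded sequence of $\theta$'s converges coordinatewise, the fields converge pointwise by Lemma 5.2, and hence uniformly on compact sets. The time-one maps then converge as well. The group law and periodicity hold for finitely supported $\theta$ by §4, and pass to the limit. ∎

**Theorem 5.4.** *There is a real analytic symplectic diffeomorphism $\Phi=(\zeta_j)$ of $\mathcal E$ onto $\ell^2_{1/2}$, with real analytic inverse, such that*
$$|\zeta_j|^2=I_j\quad\text{for all }j,\qquad d\Phi(0)=\zeta^0 .$$

Proof: The vector field $Z_0(u,p)=(0,p)$ satisfies $L_{Z_0}\omega=\omega$ and $0\le dH(Z_0)\le2H$. Average it with respect to Haar measure:
$$Z(q)=\int_{\mathbb T}dg_{-\theta}(g_\theta q)\,Z_0(g_\theta q)\,d\theta .$$
By Lemma 5.3, $Z$ is a real analytic $\mathbb T$-invariant vector field on $\mathcal E$. Since $\mathbb T$ preserves $\omega$ and $H$,
$$L_Z\omega=\omega,\qquad0\le dH(Z)\le2H .\tag{5.3}$$
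The origin is fixed by $\mathbb T$, so $Z(0)=0$.

Apply $L_Z$ to $\omega(X_j,\cdot)=dI_j$ and use $[Z,X_j]=0$. This shows that $dI_j(Z)-I_j$ is constant, and it vanishes at $0$. The flow $\varphi_t$ of $Z$ therefore satisfies
$$I_j\circ\varphi_t=e^tI_j,\qquad\varphi_t^*\omega=e^t\omega .\tag{5.4}$$
By (5.3), (5.4) and Lemma 4.2, the part of a trajectory with $t\le t_0$ lies in a compact set, for any $t_0$. Hence $\varphi_t$ is defined for all $t$. At any limit point as $t\to-\infty$ all the actions vanish. So $\varphi_tq\to0$ for every $q$.

Next we compute $dZ(0)$. In terms of the function $f$, the linear map $Z_0$ is $f\mapsto\frac12(f+\bar f)$. By Lemma 5.1, $dg_\theta(0)$ multiplies $\zeta_j^0$ by $e^{-i\theta_j}$. These maps include the scalar rotations of $f$, and averaging over those removes the antilinear term. Thus
$$Z(q)=\tfrac12q+O(\|q\|^2).$$

On a small complex ball it follows that $\|\varphi_{-t}q\|\le2e^{-t/2}\|q\|$ for $t\geq0$, and that the $t$-derivative of $e^{t/2}\varphi_{-t}q$ is $O(e^{-t/2}\|q\|^2)$. So
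$$\Psi(q)=\lim_{t\to\infty}e^{t/2}\varphi_{-t}(q)$$
exists uniformly there. It is holomorphic and tangent to the identity, hence invertible near $0$.

Every real trajectory enters this ball in backward time. Thus $\Psi$ is defined on all of $\mathcal E$, and $\Psi=e^{t/2}\Psi\circ\varphi_{-t}$. This identity shows that $\Psi$ is everywhere a local analytic diffeomorphism. It is injective, because any two points can be carried together into a neighborhood of $0$ where it is injective. It is onto, because its range contains a neighborhood of $0$ and is invariant under dilation.

By (5.4) each map $e^{t/2}\varphi_{-t}$ is symplectic, and so is the limit $\Psi$. By (5.4) and Lemma 5.1,
$$I_j(q)=\lim_{t\to\infty}e^tI_j(\varphi_{-t}q)=|\zeta_j^0(\Psi q)|^2 .$$
Take $\Phi=\zeta^0\circ\Psi$. ∎

## 6. Complete integrability of the affine Toda flows.

In the coordinates of Theorem 5.4, $g_\theta$ multiplies $\zeta_j$ by $e^{-i\theta_j}$. The level sets of the actions are therefore exactly the orbits of $\mathbb T$. The function $\mu$ is constant on orbits and determines the actions, so these are also the isospectral sets. Each is a compact torus, with one circle for every nonzero action. Every nonnegative sequence with $\sum(1+|n|)I_j<\infty$ occurs.

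**Theorem 6.1.** *The Hamiltonian $H$ is a function of the actions alone. Every solution of (1.1) with data in $H^1\times L^2$ is given by*
$$\zeta_j(t)=e^{-it\Omega_j(I)}\zeta_j(0),\qquad\Omega_j=\partial H/\partial I_j .\tag{6.1}$$
*In particular $t\mapsto(u,u_t)$ is almost periodic, in the sense of Bohr, with values in $H^1\times L^2$. The data of quasiperiodic solutions are dense.*

Proof: The function $K=H\circ\Phi^{-1}$ is real analytic and $\mathbb T$-invariant, so it depends only on the $|\zeta_j|^2$. Since it is analytic and radial in $\zeta_j$, we have $\partial K/\partial\bar\zeta_j=\Omega_j\zeta_j$, where $\Omega_j$ is real, continuous and $\mathbb T$-invariant.

A solution with data in $H^2\times H^1$ is a $C^1$ curve in $\mathcal E$ satisfying $\omega(q_t,\cdot)=dH$. As $\Phi$ is symplectic, $\dot\zeta_j=-i\Omega_j\zeta_j$. The actions are therefore constant, and (6.1) follows. It extends to all data by continuity of the flow, of $\Phi$ and of the $\Omega_j$.

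The curve (6.1) is the uniform limit in $\ell^2_{1/2}$ of its finite truncations, so it is almost periodic. It lies in a compact torus, on which $\Phi^{-1}$ is uniformly continuous. Hence the solution is almost periodic as well. Finitely supported sequences are dense, and they give quasiperiodic solutions. ∎

The Toda equations of the twisted affine root systems are restrictions of equations (1.1) to invariant subspaces [OT]. Their periodic solutions of finite energy are therefore also almost periodic in time. For example, $\mathfrak{sl}_3$ with $(\beta_1,u)=(\beta_2,u)=\phi$ gives the Tzitzéica equation
$$\phi_{tt}-\phi_{xx}+c\,(e^\phi-e^{-2\phi})=0,\qquad c>0 .$$
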